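\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\tcbset{colback=blue!3!white,colframe=blue!40!black,boxrule=0.8pt}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\mono}{mono}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Avg}{Avg}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\RCN}{\mathcal{RCN}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{question*}{Main Question}

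\title{Phylogenetic Reconstruction from Sampled Quartets\\ at the Optimal Rate in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unknown phylogenetic tree on $n$ taxa is observed through uniformly random quartets, each mislabeled with probability $\eta<2/3$. The goal is a tree within quartet distance $\eps$ of it. Put $\theta=1-3\eta/2$. Arvanitakis, Chatziafratis, Luo and Makarychev (STOC 2026) showed that $O(n)$ samples suffice for fixed $\eps$ and $\eta$. Their algorithm uses $O(n/(\eps^{10}\theta^2))$ samples and $(1/\eps)^{O(1/\eps)}\poly(n)$ time.

We determine the sample complexity up to an absolute constant factor in all parameters, and we attain it in time polynomial in the size of the input. For $\eps\ge n^{-2}$ and failure probability $\delta$, the answer is $\Theta\big((n+\log(1/\delta))/(\eps\theta^2)\big)$. We also give the tight bound for every smaller $\eps$, down to exact recovery, which takes $\Theta(n^3\log n/\theta^2)$ samples. The algorithm tolerates the optimal amount of arbitrary contamination, up to a constant factor. It repeatedly halves the error of a candidate tree, by locating the quartets that may be wrong and relabeling them with a semidefinite program. Along the way we obtain a constant-factor approximation for Minimum Quartet Inconsistency.
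\end{abstract}

\section{Introduction}

How many noisy observations, each on four species, are needed to recover an evolutionary tree, and can an efficient algorithm make do with that many? Assembling a tree from its four-leaf subtrees, or \emph{quartets}, is a basic task in phylogenetics \citep{SS03}. It is hard in the worst case. Deciding whether a set of quartets fits one tree is $\mathsf{NP}$-complete \citep{Steel92}, and under the Unique Games Conjecture no efficient algorithm satisfies noticeably more quartets than a random tree \citep{CM23}.

Dense and random instances are easier. \citet{JKL01} gave an approximation scheme for the case where all $\binom n4$ quartets are present, and \citet{SY11} gave one for $O(n^2\log n)$ random quartets of a tree. \citet{ACLM26} recently brought the sample size down to $O(n)$ for every fixed accuracy, even with noise. This paper settles the dependence on the remaining parameters.

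\subsection{Learning Trees from Random Quartets}

Let $L$ be a set of $n\ge4$ taxa. A \emph{tree} is an unrooted tree with leaf set $L$ and internal degrees $3$. A \emph{quadruple} $q=\{a,b,c,d\}\subseteq L$ has three possible quartets, $ab|cd$, $ac|bd$ and $ad|bc$, and a tree $T$ displays exactly one of them, $T(q)$. A \emph{labeling} assigns a quartet to every quadruple. The \emph{quartet distance} $\dist$ between two trees or labelings is the fraction of quadruples on which they disagree.

\paragraph{Random classification noise.} A sample $(q,Y)$ from $\RCN_\eta(T)$ consists of a uniformly random quadruple $q$ and a label $Y$. The label is $T(q)$ with probability $1-\eta$, and it is each of the other two quartets with probability $\eta/2$. Equivalently, $Y$ is copied from $T$ with probability
\[
\theta=1-\tfrac32\eta\in(0,1]
\]
and is uniformly random otherwise.

\begin{problem}[Tree Learning]\label{prob:learn}
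Given $m$ independent samples from $\RCN_\eta(T)$ for an unknown tree $T$, output a tree $\widehat T$ such that $\dist(\widehat T,T)\le\eps$ with probability at least $1-\delta$.
\end{problem}

Distinct trees are at distance greater than $n^{-3}$ (Fact~\ref{fact:five}). So $\eps=n^{-3}$ is exact recovery, and the whole range of accuracies is $n^{-3}\le\eps\le1$.

The algorithm of \citet{ACLM26} runs in time $(1/\eps)^{O(1/\eps)}\poly(n)$. Its analysis, for fixed $\eps$ and large $n$, uses $O(n/(\eps^{10}\theta^2))$ samples. Their bound on the Natarajan dimension gives $O(n/(\eps^2\theta^2))$ samples if time is ignored. Their lower bounds are $\Omega(n)$ in general and $\Omega(n^3)$ for exact recovery.

\begin{question*}
What is the sample complexity of Problem~\ref{prob:learn} as a function of $n$, $\eps$, $\delta$ and $\eta$? Is it attained by an algorithm whose running time is polynomial for all values of these parameters?
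\end{question*}

\subsection{Our Results: Matching Bounds for All Parameters}

Define
\[
N(\eps)=\begin{cases} n/\eps & \text{if } n^{-2}\le\eps\le1,\\[2pt] n^3\ln\dfrac{e}{\eps n^2} & \text{if } n^{-3}\le \eps\le n^{-2}.\end{cases}
\]

\begin{tcolorbox}
\begin{theorem}[Tree Learning at the Optimal Rate]\label{thm:main}
There are absolute constants $C,c>0$ and a deterministic algorithm with the following guarantee. Let $n^{-3}\le\eps\le1$ and $0\le\eta<2/3$. The algorithm is given $\eps$, $\eta$, and $m\ge CN(\eps)/\theta^2$ independent samples from $\RCN_\eta(T)$, or from any distribution within total variation distance $c\theta\eps$ of it. It runs in time $\poly(n,m)$ and outputs a tree $\widehat T$ with
\[
\Pr\big[\dist(\widehat T,T)>\eps\big]\le\exp(-c\,m\theta^2\eps).
\]
If $m\le2^n$, the algorithm does not need to be given $\eta$.
\end{theorem}
\end{tcolorbox}

\begin{tcolorbox}
\begin{theorem}[Lower Bound]\label{thm:lower}
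There are absolute constants $\eps_0,c,C>0$ such that the following holds for $n^{-3}\le\eps\le\eps_0$, $\delta\le1/10$ and $0\le\eta<2/3$. Every algorithm for Problem~\ref{prob:learn}, efficient or not, needs
\[
m\ge\frac{c}{\theta^2}\left(N(\eps)+\frac{\ln(1/\delta)}{\eps}\right)
\]
samples. If the sampling distribution may be at total variation distance $C\theta\eps$ from $\RCN_\eta(T)$, then no number of samples suffices.
\end{theorem}
\end{tcolorbox}

The two bounds match, which answers the Main Question. For example, in the range $\eps\ge n^{-2}$ the factor $\eps^{-10}$ in the sample size becomes $\eps^{-1}$, and the exponential factor in the running time disappears. Exact recovery with constant probability takes $\Theta(n^3\log n/\theta^2)$ samples.

Theorem~\ref{thm:main} also covers arbitrary labels. Suppose quadruples are uniform and the best tree mispredicts the label with probability $\mathrm{OPT}$. Taking $\eta=0$, for any $\eps\ge \mathrm{OPT}/c$ we find a tree within distance $\eps$ of the best one from $O(N(\eps))$ samples.

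\paragraph{Minimum Quartet Inconsistency.} One step of the algorithm converts a labeling into a nearby tree. Finding the nearest tree is the Minimum Quartet Inconsistency problem. The best approximation ratio for it that we are aware of is $O(n^2)$ \citep{JKL00}.

\begin{tcolorbox}
\begin{theorem}[Rounding a Labeling to a Tree]\label{thm:mqi}
There is an absolute constant $C$ and a deterministic polynomial-time algorithm that, given a labeling $h$, outputs a tree $\widehat T$ with $\dist(\widehat T,h)\le C\min_T\dist(T,h)$.
\end{theorem}
\end{tcolorbox}

We have not optimized the constants or the degree of the polynomial, and both are large.

\subsection{Further Related Work}

\citet{ACLM26b} study satisfiability and refutation of random quartet instances with no planted tree. For complete labelings, see \citet{GN03} and \citet{Lin26b} for parameterized algorithms, and \citet{Lin26a} for property testing. The last paper also shows that exact noiseless reconstruction takes $\Theta(n^3)$ non-adaptive queries. By Theorem~\ref{thm:lower}, random samples cost a further logarithmic factor. The analogous problem for rankings is noisy sorting, where \citet{MWR18} found the minimax rate and gave a multistage algorithm within logarithmic factors of it.

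Several ingredients below come from earlier work.
\begin{itemize}
\item Refining a hypothesis on a shrinking region of uncertainty is the localization method of \citet{ABL17}. It also underlies the algorithm of \citet{MWR18}.
\item Recovering a function from its low-degree correlations is the theme of the Chow parameters problem \citep{DDFS14}. Scoring quartets against a cut goes back to \citet{SR10}, and \citet{Rhodes20} showed that pairwise quartet counts determine a tree.
\item Controlling a sparse random matrix through Grothendieck's inequality follows \citet{GV16}, as in \citet{ACLM26}.
\item Charging a disagreement to one displaced element is in the spirit of \citet{DG77} and of the fragile constraints of \citet{KS09}.
\item Theorem~\ref{thm:mqi} is a reduction to the ultrametric fitting algorithm of \citet{CDKPT24}. It roots the tree at a leaf, as \citet{ABFPT99} do.
\end{itemize}

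\paragraph{Roadmap.} Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:recon} proves Theorem~\ref{thm:mqi}, and derives Theorem~\ref{thm:main} from a procedure that halves the error. Section~\ref{sec:geometry} proves the facts about trees that the procedure needs, and Section~\ref{sec:halve} describes and analyzes it. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Appendix~\ref{app:tools} states the external results we use.

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line. For a set $U$ of quadruples, $\vol(U)=|U|/\binom n4$. We write $\tau+y$ for $\tau\cup\{y\}$ and $q-y$ for $q\setminus\{y\}$. Averages over all leaves $y$ are written $\Avg_y$, and averages over all quadruples $q$ are written $\E_q$. The function $N(\eps)$ is non-increasing, $\eps N(\eps)$ is non-decreasing, and
\begin{equation}\label{eq:N}
\eps N(\eps)\ge\min\{n,\eps n^3\},\qquad \eps N(\eps)\ge\ln n .
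\end{equation}

\section{Technical Overview}\label{sec:overview}

Suppose we hold a tree $S$ at distance at most $\eps$ from the ground truth $T$. We show how to reach distance $\eps/2$ with $O(N(\eps)/\theta^2)$ samples. Any tree will do as a starting point, with $\eps=1$.

Most samples fall on quadruples that $S$ already gets right, and these contribute only noise. The first step is therefore to \emph{locate} the errors. We give each internal vertex of $S$ a weight proportional to the number of triples whose median it is. Our main structural lemma says that every wrong quadruple has a leaf $y$ whose distance to the median of the other three, measured by these weights, is at most a constant times the error rate of $y$. So the errors are covered by one ball around each leaf, and the corresponding quadruples have total volume $O(\eps)$. Such a cover has one parameter per leaf, so it can be learned without a logarithmic loss. This gives a set $U$ of volume $O(r\eps)$ that misses a volume of at most $2^{-r}\eps$ of errors, for any constant $r$.

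The second step \emph{relabels} $U$. Every internal vertex of $T$ colors the leaves by its three branches, and for every quadruple the true quartet has the most monochromatic pairs. Hence a labeling that matches the sample on these pairwise statistics must be nearly correct. We do not know the colorings, but $S$ determines each of them outside a small set of leaves. We therefore match the statistics for all colorings consistent with $S$ outside these sets. Grothendieck's inequality turns this into a semidefinite program. Only an $O(\eps)$ fraction of the samples lie in $U$, so the sampling error is $O(\sqrt{\eps n/(m\theta^2)})$. This is a small multiple of $\eps$ as soon as $m$ is a large multiple of $n/(\eps\theta^2)$.

The third step \emph{rounds} the labeling to a tree by Theorem~\ref{thm:mqi}. The constant factor lost here is absorbed by taking $r$ large.

While $\eps\ge n^{-2}$, the sample sizes of the rounds grow geometrically, so each round can have fresh samples. Below $n^{-2}$ they no longer do. In that range there are few trees near $T$, and a union bound lets all the remaining rounds share one batch.

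\section{Tree Reconstruction}\label{sec:recon}

We prove the next theorem in Section~\ref{sec:halve} and the next lemma in Section~\ref{sec:count}.

\begin{theorem}[Halving Procedure]\label{thm:halve}
There is a deterministic polynomial-time procedure \textsc{Halve} with the following guarantee. Let $n^{-3}\le\eps\le1$, and let $S$ be a fixed tree with $\dist(S,T)\le\eps$. The procedure is given $S$, $\eps$, $\eta$, and $m\ge CN(\eps)/\theta^2$ independent samples from a distribution within total variation distance $c\theta\eps$ of $\RCN_\eta(T)$. Except with probability $\exp(-cm\theta^2\eps)$, it returns a tree within distance $\eps/2$ of $T$.
\end{theorem}

\begin{lemma}\label{lem:count}
For $n^{-3}\le\eps\le n^{-2}$, at most $\exp(C\eps N(\eps))$ trees lie within distance $\eps$ of a given tree.
\end{lemma}

\begin{fact}\label{fact:five}
If two trees disagree on $q$ and $x\notin q$, then they disagree on $\tau+x$ for some triple $\tau\subset q$. Hence distinct trees are at distance at least $(n-3)/\binom n4>n^{-3}$.
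\end{fact}

This holds because a tree rooted at $x$ is determined by its rooted triplets, which are its quartets containing $x$.

\subsection{The Main Loop}

We first prove Theorem~\ref{thm:main} when $\eta$ is given. Start from an arbitrary tree. For $j=0,1,\dots$, as long as $\eps_j=2^{-j}\ge\eps$, apply \textsc{Halve} to the current tree with parameter $\eps_j$. If every round succeeds, the final tree is within distance $\eps$ of $T$.

Let $\eps_*=\max\{\eps,n^{-2}\}$. Each round with $\eps_j\ge n^{-2}$ receives its own batch of
\[
m_j=\Big\lfloor\frac m8\sqrt{\eps_*/\eps_j}\Big\rfloor
\]
samples. These batches use at most $m/2$ samples in total. Since $m\theta^2\ge Cn/\eps_*$ and $\eps_j\ge\eps_*$, each batch is large enough for Theorem~\ref{thm:halve}. The batch is independent of the current tree. So, given that the earlier rounds succeeded, round $j$ fails with probability at most $\exp(-cm\theta^2\sqrt{\eps_*\eps_j})$.

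All rounds with $\eps_j<n^{-2}$ use the same batch, consisting of the remaining samples. By Theorem~\ref{thm:halve} and Lemma~\ref{lem:count}, the probability that \textsc{Halve} fails on this batch for \emph{some} tree within distance $\eps_j$ of $T$ is at most
\[
\exp\big(C\eps_jN(\eps_j)-cm\theta^2\eps_j\big)\le\exp(-cm\theta^2\eps_j/2).
\]
Here we used $N(\eps_j)\le N(\eps)$ and took the constant in Theorem~\ref{thm:main} large.

In both groups of rounds, the exponents grow geometrically from a value of at least $cm\theta^2\eps$, and this value is at least a large constant. The total failure probability is therefore at most $\exp(-c'm\theta^2\eps)$. There are $O(\log n)$ rounds, so the running time is polynomial.

\subsection{Verification Step: Unknown Noise Rate}

Now suppose that $\eta$ is not given and $m\le2^n$. Our assumption on $m$ implies $\theta\ge m^{-1/2}$. For each value $\theta'=(1+c\eps)^{-j}\ge m^{-1/2}$, $j\ge0$, run the main loop on the first half of the sample with noise parameter $\theta'$ and accuracy $\max\{\eps/4,n^{-3}\}$. This produces $O(n^3\log m)$ candidate trees. Output the one that mispredicts the fewest labels in the second half.

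One of the guesses satisfies $\theta\le\theta'\le(1+c\eps)\theta$, and its noise model is within total variation distance $c\theta\eps$ of the true one. So, except with probability $\exp(-cm\theta^2\eps)$, some candidate $T_0$ has $\dist(T_0,T)\le\eps/4$. (If the accuracy used was $n^{-3}$, then $T_0=T$.)

Let $T_1$ be a candidate with $d=\dist(T_1,T)>\eps$. Under $\RCN_\eta(T)$, a tree at distance $d$ mispredicts the label with probability $\eta+\theta d$. Allowing for contamination, the variable $\ind{Y\ne T_1(q)}-\ind{Y\ne T_0(q)}$ has mean at least $\theta d/2$ and second moment at most $2d$. By Bernstein's inequality, $T_1$ does at least as well as $T_0$ with probability at most $\exp(-cm\theta^2\eps)$. There are $O(n^4)$ candidates, and $m\theta^2\eps\ge C\ln n$ by \eqref{eq:N}. A union bound completes the proof of Theorem~\ref{thm:main}.

\subsection{Rounding Step: Proof of Theorem~\ref{thm:mqi}}

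Fix a leaf $o$. For distinct $x,y\ne o$ define
\begin{align*}
A_h(x,y)&=1+\big|\{z\notin\{x,y,o\}: h(\{x,y,z,o\})=xz|yo\}\big|,\\
D_h(x,y)&=2\max\{A_h(x,y),A_h(y,x)\}+\min\{A_h(x,y),A_h(y,x)\}.
\end{align*}
Use Theorem~\ref{thm:ultra} to fit an ultrametric $D'$ to $D_h$. Refine the rooted tree of $D'$ to a binary tree, and attach $o$ at its root to obtain $T_o$. The algorithm does this for every $o$ and returns the tree $T_o$ closest to $h$.

Let $T$ be a tree closest to $h$, and suppose they disagree on $k$ quadruples. Choose $o$ so that $k_o\le4k/n$ of these contain $o$, and root $T$ at $o$. Let $v$ be the lowest common ancestor of $x$ and $y$, and let its two children have $a_v\ge b_v$ leaves. Then $D_T(x,y)=2a_v+b_v$, and we denote this value by $D_T(v)$. If $w$ is the parent of $v$ and the sibling of $v$ has $p$ leaves, then
\begin{equation}\label{eq:gap}
D_T(w)-D_T(v)=b_v+2p-\min\{a_v+b_v,\,p\}\ge b_v+p .
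\end{equation}
In particular, $D_T$ is an ultrametric.

Changing the label of one quadruple containing $o$ changes three entries of $D_h$, by at most $3$ each. Hence $\|D_h-D_T\|_1\le9k_o$, where the norm is a sum over unordered pairs. By Theorem~\ref{thm:ultra} and the triangle inequality, the error $\Delta=|D'-D_T|$ satisfies $\|\Delta\|_1\le Ck_o$.

Consider a quartet $xy|zo$ of $T$ that $T_o$ does not display. Let $v$ be the lowest common ancestor of $x,y$ in $T$, and let $w$ be that of $x,z$. Name the leaves so that $y$ is under the smaller child of $v$, with ties broken in a fixed way. Since $T_o$ does not display the quartet, $D'(x,y)\ge D'(x,z)$. So the gap $g=D_T(w)-D_T(v)$ satisfies $g\le\Delta(x,y)+\Delta(x,z)$, and one of two cases holds.
\begin{itemize}
\item $g\le2\Delta(x,y)$. Fix $\{x,y\}$ and take the highest $w$ for which this holds. Summing the terms $p$ in \eqref{eq:gap} from $v$ up to $w$ shows that there are at most $2\Delta(x,y)$ choices of $z$.
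\item $g\le2\Delta(x,z)$. Fix the ordered pair $(x,z)$ and take the lowest ancestor $v$ of $x$ for which this holds. Summing the terms $b_v$ in \eqref{eq:gap} from $v$ up to $w$ shows that there are at most $2\Delta(x,z)$ choices of $y$.
\end{itemize}
Thus $T_o$ and $T$ disagree on at most $6\|\Delta\|_1\le Ck_o$ quadruples containing $o$. By Fact~\ref{fact:five}, they disagree on at most $(n-3)Ck_o\le4Ck$ quadruples in total. The triangle inequality completes the proof.\qed

\section{Geometry of Quartet Disagreements}\label{sec:geometry}

\subsection{Medians, Colorings and Balls}

Fix a tree $S$. The three paths between the leaves of a triple $\tau$ meet at one vertex, its \emph{median} $\med(\tau)$. Each of the three branches at the median contains one leaf of $\tau$. Let $\chi^S_\tau:L\to\tau$ color every leaf by the element of $\tau$ in its branch. The color of $y\in\tau$ is $y$ itself, and the color of $y\notin\tau$ is the partner of $y$ in the quartet $S(\tau+y)$. Given a second tree $S'$, we say that $\tau$ \emph{miscolors} $y$ if $\chi^S_\tau(y)\ne\chi^{S'}_\tau(y)$. This happens exactly when $y\notin\tau$ and the two trees disagree on $\tau+y$.

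If $S(q)=ab|cd$, the \emph{middle path} of $q$ runs from $\med(\{a,b,c\})$ to $\med(\{a,c,d\})$ and includes both ends. A triple $\tau$ \emph{resolves} $q$ in $S$ if its median is on this path. For a coloring $\chi$ and a quartet $\sigma$, let $\mono(\chi,\sigma)\in\{0,1,2\}$ be the number of monochromatic pairs among the two pairs of $\sigma$.

\begin{fact}\label{fact:score}
\textup{(a)} For each quartet $\sigma\ne S(q)$ on $q$,
\[
\mono(\chi^S_\tau,S(q))-\mono(\chi^S_\tau,\sigma)\ge\ind{\tau\text{ resolves }q\text{ in }S}.
\]
\textup{(b)} If $\tau$ resolves $q$ in $S$ and $S'(q)\ne S(q)$, then $\tau$ miscolors a leaf of $q$.
\end{fact}

Indeed, if $\tau$ does not resolve $q$, then three leaves of $q$ share a color and all three quartets have the same score. If $\tau$ resolves $q$, then some color appears exactly twice on $q$, and any such color marks a pair of $S(q)$.

The \emph{weight} $\mu(W)$ of a set $W$ of vertices is the number of triples with median in $W$, divided by $\binom{n-1}3$. If $W$ is a nonempty connected set of internal vertices, deleting it splits $L$ into $|W|+2$ \emph{parts}. A triple has its median in $W$ if and only if it is \emph{transversal}, meaning that it meets three different parts.

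\begin{fact}\label{fact:parts}
Let a set $X$ be partitioned into parts $Z_1,Z_2,\dots$ of non-increasing size. Put $\alpha=|X|-|Z_1|$ and $\beta=\alpha-|Z_2|$. Every transversal triple has an ordering in the box $X\times(X\setminus Z_1)\times(X\setminus(Z_1\cup Z_2))$. The number of transversal triples is between $|X|\alpha\beta/6$ and $|X|\alpha\beta$.
\end{fact}

For the lower bound, pick the three elements one at a time from different parts. There are at least $|X|$, $\alpha$ and $\beta$ choices. In particular, every connected set $W$ of internal vertices satisfies
\begin{equation}\label{eq:minweight}
\mu(W)\ge|W|^2/n^2 .
\end{equation}
We also use that a branch with $z$ leaves contains the medians of at most $z^2n/2$ triples, because each such triple has two leaves in the branch.

The \emph{ball} $B(y,s)$ around a leaf $y$ is the set of internal vertices $v$ such that the path from $y$ to $v$, including $v$, has weight at most $s$. It is connected, and by \eqref{eq:minweight} it is empty for $s<n^{-2}$. Define
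\[
\cT(y,s)=\{\tau\not\ni y:\med(\tau)\in B(y,s)\},\qquad U(y,s)=\{\tau+y:\tau\in\cT(y,s)\}.
\]

\begin{lemma}\label{lem:ball}
We have $\mu(B(y,s))\le5s$, and hence $\vol(U(y,s))\le20s/n$.
\end{lemma}

\begin{proof}
Assume that $B=B(y,s)$ is nonempty. Let $v_*$ be an internal vertex all of whose branches have at most $n/2$ leaves, and let $v_0$ be the vertex of $B$ nearest to $v_*$. From $v_0$, walk into each of its two largest branches. At every later vertex, head into the larger of the two branches ahead, and stop just before leaving $B$. The two walks form a path $P\subseteq B$. It is covered by two paths from $y$, so $\mu(P)\le2s$.

At a vertex of $P$ other than $v_0$, the branch behind the walk contains $v_*$ and so has at least $n/2$ leaves. Thus at every vertex of $P$, the branch that the walks pass by is a smallest one. Every vertex of $B\setminus P$ lies in one of these branches. If the branch sizes at $v\in P$ are $p_1\le p_2\le p_3$, then $v$ is the median of $p_1p_2p_3$ triples. Its smallest branch contains the medians of at most $p_1^2n/2\le\frac32p_1p_2p_3$ triples. Therefore $\mu(B)\le\frac52\mu(P)\le5s$.
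\end{proof}

\subsection{Every Disagreement Is Near One of Its Leaves}

\begin{lemma}[Localization]\label{lem:local}
Let $S,S'$ be trees. Let $e_y$ be the fraction of the quadruples containing $y$ on which they disagree, so that $\Avg_ye_y=\dist(S,S')$. Define balls in $S$. Then every $q$ with $S(q)\ne S'(q)$ lies in $U(y,500e_y)$ for some $y\in q$.
\end{lemma}

\begin{proof}
In this proof we drop the common denominator $\binom{n-1}3$. So weights count triples, and $e_y$ counts the triples that miscolor $y$. Medians, paths and parts refer to $S$ unless we say otherwise.

Let $P$ be the middle path of $q$ and let $\ell$ be its weight. Define $Z_1,Z_2,\dots$ and $\alpha\ge\beta$ from the parts of $P$ as in Fact~\ref{fact:parts}, so that $n\alpha\beta/6\le\ell\le n\alpha\beta$. The four leaves $y\in q$ lie in four different parts $Z(y)$. The \emph{arm} of $y$ is the path from $y$ to $P$, excluding $P$. Let $a_y$ be its weight. The path from $y$ to $\med(q-y)$ has weight $a_y+\ell$. Suppose, for a contradiction, that
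\[
e_y<(a_y+\ell)/500\qquad\text{for all }y\in q .
\]
Call $y$ \emph{far} if $a_y\ge4\ell$, and \emph{near} otherwise. A near leaf has $e_y<\ell/100$.

\medskip\noindent\emph{Step 1: far leaves lie in large parts.} Let $y$ be far and put $Z=Z(y)$. Then $|Z|^2n/2\ge a_y\ge\frac23n\alpha\beta$, so $|Z|>\beta$. It follows that $Z$ is $Z_1$ or $Z_2$, and that $|Z_1|\ge n/3$. If $Z=Z_2$, it also follows that $|Z_2|\ge\alpha/2$. In both cases
\begin{equation}\label{eq:Z}
|Z|\,(n-|Z|)\ge n\alpha/4 .
\end{equation}
Fix two leaves $b,c\in q$ outside $Z_1\cup Z_2$. They are near. Call two leaves other than $b,c$ \emph{aligned} if, in $S'$, they join the path from $b$ to $c$ at the same vertex. This is an equivalence relation. The quartet that $S'$ displays on $\{b,c,x,x'\}$ depends only on the classes of $x$ and $x'$.

\medskip\noindent\emph{Step 2: a far leaf is aligned with most of its part.} Let $y$ be far and $Z=Z(y)$. Consider a triple $\tau$ whose median lies in the branch spanned by $Z$. In $S$ it gives $b$ and $c$ the same color $t_3$, and its other two elements $t_1,t_2$ lie in $Z$. We observe:
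\begin{quote}
$(*)$ If $\tau$ miscolors neither $b$ nor $c$, then all leaves that have color $t_1$ or $t_2$ in $S'$ are aligned. In particular, $t_1$ and $t_2$ are aligned.
\end{quote}
The reason is that in $S'$ the whole path from $b$ to $c$ then lies in the branch of $t_3$.

Let $Z^*$ be a largest class of aligned leaves within $Z$, and put $z=|Z\setminus Z^*|$. There are at least $z|Z|/2$ pairs in $Z$ that are not aligned. By $(*)$, each of them, together with any leaf outside $Z$, forms a triple that miscolors $b$ or $c$. Using \eqref{eq:Z},
\[
zn\alpha/8\le e_b+e_c<\ell/50\le n\alpha\beta/50 .
\]
Hence $z\le\beta/2$, and $|Z^*|\ge|Z|/2$.

We claim that $y\in Z^*$. Suppose not. A triple with median on the arm of $y$ gives $y$ the color $t_1$ or $t_2$ in $S$. By $(*)$, either it miscolors one of $y,b,c$, or both $t_1$ and $t_2$ lie in $Z\setminus Z^*$. So
\[
a_y\le e_y+e_b+e_c+\frac{z^2n}2\le\frac{a_y+\ell}{500}+\frac\ell{50}+\frac{3\ell}4 ,
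\]
which contradicts $a_y\ge4\ell$. We write $Z^*(y)$ for this class.

\medskip\noindent\emph{Step 3: replacing the far leaves.} Call a triple \emph{useful} if it resolves $q$ and contains a leaf of $Z^*(y)$ for every far $y$. There are at least $\ell/24$ useful triples:
\begin{itemize}
\item If no leaf is far, there are $\ell$.
\item If only $Z_1$ contains a far leaf, choose a leaf of its class $Z^*$ and a pair from two other parts. This gives at least $(n/6)(\alpha\beta/2)$ triples.
\item If $Z_2$ contains a far leaf, choose a leaf of $Z_1$ (from its class $Z^*$ if $Z_1$ also contains a far leaf), a leaf of the class $Z^*$ in $Z_2$, and a leaf outside $Z_1\cup Z_2$. This gives at least $(n/6)(\alpha/4)\beta$ triples.
\end{itemize}
Given a useful $\tau$, replace each far leaf $y$ of $q$ by the element of $\tau$ in $Z^*(y)$, and call the result $q'$. Each replacement stays within a part, so it preserves the middle path and the quartet in $S$. It also stays within an alignment class, so it preserves the quartet in $S'$. Thus $\tau$ resolves $q'$ in $S$, and $S(q')\ne S'(q')$. By Fact~\ref{fact:score}(b), $\tau$ miscolors a leaf of $q'$. A triple never miscolors its own elements, so this leaf is a near leaf of $q$. Therefore $\ell/24<4\cdot\ell/100$, a contradiction.
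\end{proof}

\subsection{Few Trees Are Very Close: Proof of Lemma~\ref{lem:count}}\label{sec:count}

Fix $S$ and put $k=\eps n^3\in[1,n]$. Given $S'$ with $\dist(S,S')\le\eps$, let $W=\bigcup_yB(y,500e_y)$. By Lemma~\ref{lem:ball}, $\mu(W)\le2500n\eps$. If the connected components of $W$ have sizes $j_1,j_2,\dots$, then \eqref{eq:minweight} gives $\sum_ij_i^2\le2500k$.

By Lemma~\ref{lem:local}, the middle path of every disagreement lies in $W$. Consider an edge of $S$ with an end outside $W$. The two trees agree on all quadruples with two leaves on each side of this edge, so its split is also a split of $S'$. Hence $S'$ is obtained from $S$ by replacing each component of $W$ with another binary tree on the same parts. For a component of size $j$ there are $(2j-1)!!\le2^{j^2}$ ways to do this. The number of trees $S'$ is therefore at most
\[
2^{2500k}\sum_{i\le2500k}\binom ni\le\exp\big(Ck\ln(en/k)\big)=\exp(C\eps N(\eps)).\qquad\qed
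\]

\subsection{The Triples of a Ball Resolve Its Quadruples}

The set $\cT(y,s)$ consists of the transversal triples of a partition of $L\setminus\{y\}$. The next lemma applies to any such set and to any tree $T$, which need not be related to the partition. Its proof uses the counting of complete $3$-partite hypergraphs that goes back to \citet{Erdos64}.

\begin{lemma}\label{lem:resolve}
Let $T$ be a tree and $y$ a leaf. Let $\cT\ne\emptyset$ be the set of transversal triples of a partition of $L\setminus\{y\}$, and let $f:\cT\to[0,1]$ have mean $p$. For independent uniform $\tau,\tau'\in\cT$,
\[
\E\big[f(\tau)\,\ind{\tau'\text{ resolves }\tau+y\text{ in }T}\big]\ge c\,p^{64}.
\]
\end{lemma}

\begin{proof}
Let $X_1\times X_2\times X_3$ be the box from Fact~\ref{fact:parts}, and fix one ordering in the box for each triple of $\cT$. Define $\tilde f$ on the box to equal $f$ on these orderings and $0$ elsewhere. Its mean is at least $p/6$. Draw twelve independent uniform \emph{tokens} $x^t_1,\dots,x^t_4\in X_t$, four of each \emph{type} $t=1,2,3$. Three applications of Jensen's inequality give
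\begin{equation}\label{eq:jensen}
\E\prod_{i,j,k\le4}\tilde f(x^1_i,x^2_j,x^3_k)\ge(p/6)^{64}.
\end{equation}

Suppose the product is nonzero. Then every choice of one token of each type is the fixed ordering of a triple in $\cT$, and tokens of different types sit at different leaves. We claim that there are two choices $\tau,\tau'$ with no token in common such that $\tau'$ resolves $\tau+y$.

Root $T$ at $y$. Let $v$ be a lowest vertex that has, for each of two types, at least two tokens of that type below it. It is an internal vertex. Some type has at most two tokens below $v$. Otherwise each type would have two tokens below one child of $v$, and two types would share a child, contrary to the choice of $v$. Say type $3$ has the fewest tokens below $v$. Then two tokens of type $3$ are not below $v$, and types $1$ and $2$ each have at least two tokens below $v$. By the choice of $v$, some token of type $1$ and some token of type $2$ lie below different children of $v$.

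Let $\tau'$ consist of these two tokens and a token of type $3$ that is not below $v$. Its median is $v$. Let $\tau$ consist of another token of type $1$ and another of type $2$ below $v$, and another token of type $3$ not below $v$. Exactly two leaves of $\tau+y$ lie in the branch above $v$, so $\tau'$ resolves $\tau+y$. This proves the claim.

The product in \eqref{eq:jensen} is thus at most the sum, over the $64\cdot27$ ordered pairs of disjoint choices, of $\tilde f(\tau)\ind{\tilde f(\tau')>0,\ \tau'\text{ resolves }\tau+y}$. In each term, $\tau$ and $\tau'$ are independent and uniform in the box. The box has at least $|\cT|$ points, so the expectation of each term is at most the expectation in the lemma.
\end{proof}

\section{The Halving Procedure and Its Analysis}\label{sec:halve}

We now prove Theorem~\ref{thm:halve}. Let $\cE$ be the set of quadruples on which $S$ and $T$ disagree, so $\vol(\cE)\le\eps$. Balls are defined in the known tree $S$.

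Let $r$ be a large integer, fixed at the end of the proof, and put $\gamma=2^{-r}$. Constants $c_r$ may depend on $r$, and so may the constants in Theorem~\ref{thm:halve}. Constants written $C$ or $c$ in this section do not. We split the sample into $r+1$ batches of size $m'=\lfloor m/(r+1)\rfloor$. We may assume that $m'\theta^2/N(\eps)$ is as large as we need in terms of $r$.

\begin{tcolorbox}
\textsc{Halve}$(S,\eps)$
\begin{enumerate}
\item \emph{Locate.} Use $r$ batches to choose a radius $s_y$ for every leaf, and set $U=\bigcup_yU(y,s_y)$.
\item \emph{Relabel.} Use the last batch to compute, by semidefinite programming, a fractional labeling $h$ that equals $S$ outside $U$.
\item \emph{Round.} Give each quadruple its heaviest label under $h$, and apply Theorem~\ref{thm:mqi}.
\end{enumerate}
\end{tcolorbox}

\paragraph{Contamination.} We may assume that the sampling distribution is within total variation distance $\gamma\theta\eps/64$ of $\RCN_\eta(T)$. Couple each sample, independently, with a \emph{clean} sample from $\RCN_\eta(T)$, so that the two differ with at most this probability. By the Chernoff bound, except with probability $\exp(-c_rm'\theta\eps)$,
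\begin{equation}\label{eq:corrupt}
\text{in every batch, at most $\gamma\theta\eps m'/32$ samples differ from their clean versions.}
\end{equation}
We prove concentration for the clean samples and then account for the differences using \eqref{eq:corrupt}.

\subsection{Locating the Errors}

Put $s_0=\max\{\eps,n^{-2}\}$, and let $G=\{s_0,2s_0,4s_0,\dots\}$, ending at the first value that is at least $500$. Apply Lemma~\ref{lem:local} to $S$ and $T$. Round each radius $500e_y$ down to $0$ if it is less than $n^{-2}$, and up to an element of $G$ otherwise. This gives radii $s_y^*\le1000e_y+\eps$, unknown to the algorithm, with
\begin{equation}\label{eq:cover}
\cE\subseteq\bigcup_yU(y,s^*_y),\qquad\Avg_ys_y^*\le C_1\eps,\qquad C_1=1001 .
\end{equation}

The algorithm starts with all $s_y=0$ and makes $r$ passes. In pass $i$, let $U=\bigcup_yU(y,s_y)$ for the current radii, and put $\lambda=2^{-i}/(16C_1)$. Using the samples $(q_j,Y_j)$ of batch $i$, it computes for each leaf $y$ and each $s\in G$
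\[
\hat g_y(s)=\frac n{4\theta m'}\sum_j\ind{q_j\in U(y,s)\setminus U}\,\big(\ind{Y_j\ne S(q_j)}-\eta\big).
\]
It lets $t_y$ be the largest $s\in G$ with $\hat g_y(s)\ge\lambda s$, or $0$ if there is none, and replaces $s_y$ by $\max\{s_y,t_y\}$.

\begin{lemma}\label{lem:locate}
Except with probability $\exp(-c_rm'\theta^2\eps)$, the final radii satisfy $\Avg_ys_y\le Cr\eps$ and $\vol(\cE\setminus U)\le\gamma\eps$.
\end{lemma}

\begin{proof}
Consider one pass, and condition on the earlier batches. A clean label differs from $S(q)$ with probability $\eta+\theta\ind{q\in\cE}$. So on clean samples, $\hat g_y(s)$ is an unbiased estimate of
\[
g_y(s)=\tfrac n4\vol\big((U(y,s)\cap\cE)\setminus U\big).
\]
Put $g_y(0)=\hat g_y(0)=0$ and
\[
\xi_y=\max_{s\in G\cup\{0\}}\big(|\hat g_y(s)-g_y(s)|-\lambda s/2\big)\ge0 .
\]

\emph{Concentration.} Take clean samples first. If $\Avg_y\xi_y>\gamma\eps/16$, then there are radii $s'_y\in G\cup\{0\}$, with average $\bar s$, and signs such that
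\[
\Avg_y\pm\big(\hat g_y(s'_y)-g_y(s'_y)\big)>\lambda\bar s/2+\gamma\eps/16 .
\]
For fixed radii and signs, the left side is the centered average of $m'$ independent variables. Each is bounded by $1/\theta$ and vanishes outside $\bigcup_yU(y,s'_y)$, a set of volume at most $20\bar s$ by Lemma~\ref{lem:ball}. By Bernstein's inequality, the displayed event has probability at most $\exp(-c_rm'\theta^2(\eps+\bar s))$. Put $\kappa=c_rm'\theta^2s_0/n$. We may assume $\kappa\ge N(\eps)s_0/n\ge1$, which gives $ne^{-\kappa}\le\min\{n,\eps n^3\}\le\eps N(\eps)$. The sum over all radii and signs is at most
\[
e^{-c_rm'\theta^2\eps}\Big(1+2\sum_{j\ge0}e^{-2^j\kappa}\Big)^n\le\exp\big(-c_rm'\theta^2\eps+4\eps N(\eps)\big)\le\exp(-c_rm'\theta^2\eps/2).
\]
Changing one sample changes $\Avg_y\xi_y$ by at most $2/(\theta m')$. By \eqref{eq:corrupt}, we may therefore assume that in every pass the actual samples satisfy
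\[
\Avg_y\xi_y\le\gamma\eps/8 .
\]

\emph{Progress.} Let $\rho_i=\vol(\cE\setminus U)$ after pass $i$. We show by induction that $\rho_i\le2^{-i}\eps$, starting from $\rho_0\le\eps$. Consider pass $i$.

From $\hat g_y(t_y)\ge\lambda t_y$ we get $\lambda t_y/2\le g_y(t_y)+\xi_y$. Also $\Avg_yg_y(t_y)\le\rho_{i-1}$, because each quadruple contains four leaves. Hence
\[
\Avg_yt_y\le\frac2\lambda\Big(\rho_{i-1}+\frac{\gamma\eps}8\Big)\le96C_1\eps .
\]
Summing over the passes gives the bound on the radii.

By \eqref{eq:cover}, an error that is still uncovered after the pass lies in $U(y,s_y^*)$ for some $y$ with $s^*_y>t_y$. For such $y$ we have $\hat g_y(s^*_y)<\lambda s^*_y$, so $g_y(s_y^*)\le\frac32\lambda s_y^*+\xi_y$. Therefore
\[
\rho_i\le4\Avg_y\Big(\frac32\lambda s_y^*+\xi_y\Big)\le6\lambda C_1\eps+\frac{\gamma\eps}2\le2^{-i}\eps .\qedhere
\]
\end{proof}

From now on we fix radii satisfying Lemma~\ref{lem:locate}, and write $\cT_y=\cT(y,s_y)$ and $U_y=U(y,s_y)$. Call $y$ \emph{active} if $\cT_y\ne\emptyset$, and let $n_0$ be the number of active leaves. An active leaf has $s_y\ge n^{-2}$. So Lemma~\ref{lem:ball} and \eqref{eq:N} give
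\begin{equation}\label{eq:u}
u:=\sum_y\vol(U_y)\le Cr\eps,\qquad n_0\le Cr\min\{n,\eps n^3\}\le Cr\eps N(\eps).
\end{equation}

\subsection{The SDP}

A \emph{fractional labeling} $h$ assigns to each quadruple a probability distribution over its three quartets. Trees are special cases.

\paragraph{Weights.} We test the quadruples of $U_y$ against the triples of $\cT_y$. For a quadruple $q$ and a triple $\tau$ put
\[
w(q,\tau)=\sum_{y\in q\text{ active}}\frac{\ind{q\in U_y}\,\ind{\tau\in\cT_y}}{|\cT_y|}.
\]
This vanishes for $q\notin U$. Directly from the definition, using Cauchy--Schwarz on the four terms for the last bound,
\begin{equation}\label{eq:w}
\sum_\tau w(q,\tau)\le4,\qquad\sum_\tau\E_qw(q,\tau)=u,\qquad\sum_\tau\E_qw(q,\tau)^2\le\frac{4n_0}{\binom n4}.
\end{equation}

\paragraph{Free leaves.} Let $\pi(x,\tau)=\sum_{q\ni x}w(q,\tau)$. The leaves that are \emph{free} for $\tau$ are
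\[
F_\tau=\{x\in L:\ \tau+x\in U\ \text{ or }\ \pi(x,\tau)\ge1\}.
\]
For all other leaves we will trust the color $\chi^S_\tau$. We have $|U|\le u\binom n4$ and $\sum_{x,\tau}\pi(x,\tau)=4u\binom n4$, so
\begin{equation}\label{eq:F}
\sum_\tau|F_\tau|\le8u\binom n4 .
\end{equation}
Partition $L$ into at most $|F_\tau|+3$ \emph{blocks}: the singletons of $F_\tau$, and the color classes of $\chi^S_\tau$ in $L\setminus F_\tau$. For an $L\times L$ matrix $M$, let
\[
\|M\|_\tau=\max\big\{\phi^{\top}M\psi:\ \phi,\psi\in\{\pm1\}^L\text{ constant on each block}\big\}.
\]
This is a seminorm, and the maximum is unchanged if we allow entries in $[-1,1]$. Let $\sdp_\tau(M)$ be the maximum of $\sum_{a,b}M_{ab}\langle\phi_a,\psi_b\rangle$ over unit vectors $\phi_a,\psi_b$ that are constant on each block. Grothendieck's inequality, applied after summing the rows and columns in each block, gives $\|M\|_\tau\le\sdp_\tau(M)\le2\|M\|_\tau$.

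\paragraph{The program.} For a quartet $\sigma=ab|cd$, let $J_\sigma$ be the symmetric matrix with entry $\frac12$ in positions $ab,ba,cd,dc$ and $0$ elsewhere. Let $\bar J_\sigma$ be $J_\sigma$ minus the average of the three such matrices for the same quadruple. Extend both definitions linearly to distributions over quartets. A clean sample satisfies $\E[\bar J_Y\mid q]=\theta\bar J_{T(q)}$. Also $|\phi^\top\bar J_\sigma\psi|\le4$ for all sign vectors $\phi,\psi$. Using the last batch, define
\[
M_\tau(h)=\frac1{\theta m'}\sum_jw(q_j,\tau)\bar J_{Y_j}-\E_q\big[w(q,\tau)\bar J_{h(q)}\big],\qquad\Lambda(h)=\sum_\tau\|M_\tau(h)\|_\tau .
\]
The algorithm minimizes $\sum_\tau\sdp_\tau(M_\tau(h))$, to additive error $\gamma\eps$, over the fractional labelings $h$ that equal $S$ outside $U$. Each $M_\tau(h)$ is affine in $h$. Writing each $\sdp_\tau$ as the minimum of its dual program turns this into one semidefinite program of polynomial size with polynomially bounded data, so it takes polynomial time. The matrices $M_\tau(h)$ depend only on the labels in $U$, so $T$ is a valid competitor. The solution $h$ therefore satisfies
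\begin{equation}\label{eq:opt}
\Lambda(h)\le2\Lambda(T)+\gamma\eps .
\end{equation}

\subsection{Concentration for the True Tree}

\begin{lemma}\label{lem:conc}
Except with probability $\exp(-c_rm'\theta^2\eps)$, we have $\Lambda(T)\le2\gamma\eps$.
\end{lemma}

\begin{proof}
Take clean samples first. Then $\|M_\tau(T)\|_\tau$ is the maximum of the centered empirical averages of at most $4^{|F_\tau|+3}$ functions, each bounded by $4w(q,\tau)/\theta$. If $w(\cdot,\tau)$ is not identically zero, then $\tau\in\cT_y$ for some $y$, so $y\in F_\tau$ and $|F_\tau|+3\le4|F_\tau|$. We apply Theorem~\ref{thm:tools}(b), then Cauchy--Schwarz with \eqref{eq:w} and \eqref{eq:F}, and then \eqref{eq:u}:
\[
\E\Lambda(T)\le\frac C\theta\sum_\tau\sqrt{\frac{|F_\tau|\,\E_qw(q,\tau)^2}{m'}}\le\frac C\theta\sqrt{\frac{u\,n_0}{m'}}\le Cr\eps\sqrt{\frac{N(\eps)}{m'\theta^2}}\le\frac{\gamma\eps}4 .
\]

The sum $\Lambda(T)$ is itself a maximum of centered empirical averages. The functions are
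\[
(q,Y)\mapsto\frac1\theta\sum_\tau w(q,\tau)\,\phi_\tau^\top\bar J_Y\psi_\tau ,
\]
with one pair of sign vectors for each $\tau$. They are bounded by $16/\theta$ and vanish outside $U$, which has volume at most $u$. Theorem~\ref{thm:tools}(c) with $x=c_rm'\theta^2\eps$ shows that, except with probability $e^{-x}$,
\[
\Lambda(T)\le\frac{\gamma\eps}2+C\sqrt{c_ru\eps}+Cc_r\theta\eps\le\gamma\eps ,
\]
provided $c_r$ is small enough. Finally, changing one sample changes $\Lambda(T)$ by at most $32/(\theta m')$. By \eqref{eq:corrupt}, contamination adds at most $\gamma\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:halve}}

Assume that the conclusions of Lemmas~\ref{lem:locate} and~\ref{lem:conc} hold. Then $\Lambda(h)+\Lambda(T)\le7\gamma\eps$ by \eqref{eq:opt}. Let $\err(q)$ be the probability that $h(q)$ gives to the two wrong quartets, and define
\[
\Gamma=\sum_\tau\E_q\big[w(q,\tau)\,\err(q)\,\ind{\tau\text{ resolves }q\text{ in }T}\big].
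\]
We bound $\Gamma$ from above and from below.

\paragraph{Upper bound.} Let $\chi_\tau$ be the coloring that equals $\chi^T_\tau$ on $F_\tau$ and $\chi^S_\tau$ elsewhere. The indicator vectors $\phi_1,\phi_2,\phi_3$ of its color classes are constant on blocks, and $\sum_i\phi_i^\top J_\sigma\phi_i=\mono(\chi_\tau,\sigma)$. Moreover,
\[
M_\tau(h)-M_\tau(T)=\E_q\big[w(q,\tau)(J_{T(q)}-J_{h(q)})\big].
\]
Extending $\mono$ linearly to fractional labels, we obtain
\begin{equation}\label{eq:test}
\sum_\tau\E_q\Big[w(q,\tau)\big(\mono(\chi_\tau,T(q))-\mono(\chi_\tau,h(q))\big)\Big]\le3\big(\Lambda(h)+\Lambda(T)\big)\le21\gamma\eps .
\end{equation}
If $\chi_\tau$ agrees with $\chi^T_\tau$ on $q$, then by Fact~\ref{fact:score}(a) the difference of scores is at least $\err(q)\ind{\tau\text{ resolves }q\text{ in }T}$. Otherwise it is at least $-2$, and so at least that quantity minus $3$.

In the second case, $q$ contains a leaf $x\notin F_\tau$ with $\chi^S_\tau(x)\ne\chi^T_\tau(x)$. Then $\tau+x\in\cE\setminus U$ and $\pi(x,\tau)<1$. There are at most $4|\cE\setminus U|$ such pairs $(x,\tau)$. So the total weight of the second case in \eqref{eq:test} is at most $4\vol(\cE\setminus U)\le4\gamma\eps$. It follows that
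\[
\Gamma\le21\gamma\eps+12\gamma\eps=33\gamma\eps .
\]

\paragraph{Lower bound.} Assume $u>0$, since otherwise $U$ is empty and \eqref{eq:errh} below is immediate. For active $y$, let $p_y$ be the mean of $\err$ on $U_y$. We expand the definition of $w$, then apply Lemma~\ref{lem:resolve} and Jensen's inequality:
\begin{align*}
\Gamma&=\sum_{y\text{ active}}\vol(U_y)\;\E_{\tau,\tau'\in\cT_y}\big[\err(\tau+y)\,\ind{\tau'\text{ resolves }\tau+y\text{ in }T}\big]\\
&\ge c\sum_{y\text{ active}}\vol(U_y)\,p_y^{64}\ \ge\ c\,u\Big(\frac1u\sum_{y\text{ active}}\vol(U_y)\,p_y\Big)^{64}.
\end{align*}

\paragraph{Conclusion.} Outside $U$ we have $h=S$. Combining the two bounds with \eqref{eq:u},
\begin{equation}\label{eq:errh}
\E_q\err(q)\le\vol(\cE\setminus U)+\sum_{y\text{ active}}\vol(U_y)\,p_y\le\gamma\eps+Cu^{63/64}\Gamma^{1/64}\le Cr2^{-r/64}\eps .
\end{equation}
Taking the heaviest label at most doubles this error. By Theorem~\ref{thm:mqi} and the triangle inequality, the output tree is within distance $C'r2^{-r/64}\eps$ of $T$, where $C'$ does not depend on $r$. We fix $r$ so that this is at most $\eps/2$. The failure probabilities sum to at most $\exp(-c_rm\theta^2\eps)$.\qed

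\section{Lower Bound on the Sample Complexity}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by the methods of Assouad and Le Cam \citep[Chapter~2]{Tsybakov09}. Since $n^{-3}\le\eps_0$, we may assume that $n$ is large.

\paragraph{Testing two trees.} The Hellinger affinity of distributions $P,Q$ is $A=\sum_\omega\sqrt{P(\omega)Q(\omega)}$. Any test between them has average error at least $\frac12(1-\sqrt{1-A^2})\ge A^2/4$. The label distributions for two different true quartets have affinity $1-H$, where
\[
H=\big(\sqrt{1-\eta}-\sqrt{\eta/2}\big)^2\le\frac{\theta^2}{1-\eta/2}\le\frac32\theta^2 .
\]
So for two trees at distance $d$, the distributions of $m$ samples have affinity $(1-dH)^m$.

\paragraph{A family of trees.} Let $1\le g\le n/6$ be an integer. Form $\lfloor n/(3g)\rfloor$ disjoint groups, each with $g$ left anchors, $g$ right anchors and $g$ movable leaves. There are $k\ge n/6$ movable leaves. For $b\in\{0,1\}^k$, let $T_b$ be a tree in which every group is a pendant subtree with two children. One child is a caterpillar on the left anchors and the movable leaves with bit $0$. The other is a caterpillar on the right anchors and the movable leaves with bit $1$. The caterpillars follow a fixed order of the leaves, and the rest of the tree does not depend on $b$.

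Put $p=g^2n/\binom n4$, so that $24g^2/n^3\le p\le Cg^2/n^3$ and $kp\ge4g^2/n^2$. The family has two properties.
\begin{enumerate}
\item[(i)] Flipping the bit of $x$ changes only quadruples that contain $x$ and at least two more leaves of its group. It therefore moves the tree by at most $5p$.
\item[(ii)] Consider the quadruples formed by $x$, a left and a right anchor of its group, and a leaf outside the group. There are at least $g^2n/2$ of them, each reveals the bit of $x$, and they are distinct for different $x$. Decode a string $\hat b$ from any tree $\widehat T$ by majority vote over these quadruples. Then $\dist(\widehat T,T_b)\ge\frac p4|\hat b-b|$, where $|\hat b-b|$ is the Hamming distance.
\end{enumerate}
In the next two paragraphs $b$ is uniformly random.

\paragraph{The range $\eps\ge n^{-2}$.} Take $g=\lceil3n\sqrt\eps\rceil$, so $p\le C\eps/n$. Suppose $m\le cn/(\eps\theta^2)$. By (i), trees that differ in one bit give affinity at least $0.99$, so each bit is decoded wrongly with probability at least $0.4$. Then $|\hat b-b|\ge k/4$ with probability at least $0.2$. In that case (ii) gives an error of at least $kp/16>\eps$. Hence $m\ge cN(\eps)/\theta^2$ is necessary.

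\paragraph{The range $\eps<n^{-2}$.} The previous case, applied with accuracy $n^{-2}$, gives $m\ge cn^3/\theta^2$. Now take $g=1$, and give the algorithm a Poisson number of samples with mean $2m$. An algorithm for $m$ samples still succeeds with probability greater than $1/2$.

Each quadruple now depends on at most one bit. So the data split into independent pieces, one for each bit and one that is irrelevant. The two distributions of the piece for a given bit have affinity at least $\exp(-2mpH)$. Given the data, the bits are independent. Hence $|\hat b-b|$ stochastically dominates a binomial variable with $k$ trials and success probability $\nu=\frac14\exp(-4mpH)$.

Suppose $k\nu\ge8\eps n^3$, which is at least $8$. By Chebyshev's inequality, $|\hat b-b|\ge k\nu/2$ with probability at least $1/2$, and then the error is at least $pk\nu/8>\eps$. So we must have $k\nu<8\eps n^3$, which gives
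\[
m\ge\frac{cn^3}{\theta^2}\ln\frac1{192\eps n^2}.
\]
Together with $m\ge cn^3/\theta^2$, this yields $m\ge cN(\eps)/\theta^2$.

\paragraph{Confidence and contamination.} For any $\eps\in[n^{-3},\eps_0]$ take $g=\lceil3n\sqrt\eps\rceil$, so $p\le C\eps$. Start from $b=0$ and flip the bits one at a time. By (i), the distance from the starting tree changes by at most $5p$ at each step. By (ii), it ends at $kp/4\ge9\eps$ or more. So there are two trees at a distance $d$ with $2\eps<d\le C\eps$.

No output is within $\eps$ of both trees, so a learner gives a test between them. Therefore $\delta\ge\frac14(1-dH)^{2m}$, which yields $m\ge c\ln(1/\delta)/(\eps\theta^2)$. Finally, the sample distributions of the two trees are at total variation distance $\theta d\le C\theta\eps$. With that much contamination they can be made identical. This completes the proof of Theorem~\ref{thm:lower}.\qed

\appendix
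\section{Inequalities and External Results}\label{app:tools}

\begin{theorem}\label{thm:tools}
Let $X,X_1,\dots,X_m$ be independent and identically distributed. Let $\mathcal F$ be a finite set of functions with $|f|\le b$ and $\E f(X)^2\le\sigma^2$ for all $f\in\mathcal F$. Put $Z_f=\frac1m\sum_if(X_i)-\E f(X)$ and $Z=\max_fZ_f$.
\begin{enumerate}
\item[\textup{(a)}] \textup{(Bernstein.)} For $t>0$, $\Pr[Z_f\ge t]\le\exp\big(-cmt^2/(\sigma^2+bt)\big)$.
\item[\textup{(b)}] \textup{(Symmetrization and Massart's lemma; \citealp[Chapter~26]{SSBD14}.)} If $|f|\le F$ pointwise for all $f\in\mathcal F$, then $\E Z\le C\sqrt{\E[F(X)^2]\ln|\mathcal F|/m}$.
\item[\textup{(c)}] \textup{(Talagrand's inequality; \citealp{Bousquet02}.)} For $x>0$, with probability at least $1-e^{-x}$ we have $Z\le2\E Z+C\sigma\sqrt{x/m}+Cbx/m$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Grothendieck's inequality; see \citealp{AN06}]
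For every real matrix $M$, the maximum of $\sum_{i,j}M_{ij}\langle\phi_i,\psi_j\rangle$ over unit vectors is at most $1.783$ times the maximum of $\sum_{i,j}M_{ij}\phi_i\psi_j$ over signs $\phi_i,\psi_j\in\{\pm1\}$.
\end{theorem}

\begin{theorem}[\citealp{CDKPT24}]\label{thm:ultra}
There is a deterministic polynomial-time algorithm that, given $D:\binom X2\to\mathbb R_{>0}$, finds an ultrametric $D'$ on $X$ whose error $\sum_{\{x,y\}}|D'(x,y)-D(x,y)|$ is within an absolute constant factor of the minimum over all ultrametrics.
\end{theorem}

\begin{thebibliography}{99}\small
\bibitem[Agarwala et al.(1999)]{ABFPT99} R. Agarwala, V. Bafna, M. Farach, M. Paterson, and M. Thorup. On the approximability of numerical taxonomy (fitting distances by tree metrics). \emph{SIAM J. Comput.}, 1999.
\bibitem[Alon and Naor(2006)]{AN06} N. Alon and A. Naor. Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM J. Comput.}, 2006.
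\bibitem[Arvanitakis et al.(2026a)]{ACLM26} D. Arvanitakis, V. Chatziafratis, Y. Luo, and K. Makarychev. Optimal phylogenetic reconstruction from sampled quartets. \emph{STOC}, 2026. arXiv:2604.17461.
\bibitem[Arvanitakis et al.(2026b)]{ACLM26b} D. Arvanitakis, V. Chatziafratis, Y. Luo, and K. Makarychev. Strong refutation of ordering, phylogenetic, and ordinary CSPs, and new satisfiability and refutation thresholds for triplet and quartet reconstruction. arXiv:2607.13817, 2026.
\bibitem[Awasthi et al.(2017)]{ABL17} P. Awasthi, M.-F. Balcan, and P. Long. The power of localization for efficiently learning linear separators with noise. \emph{J. ACM}, 2017.
\bibitem[Bousquet(2002)]{Bousquet02} O. Bousquet. A Bennett concentration inequality and its application to suprema of empirical processes. \emph{C. R. Math.}, 2002.
\bibitem[Chatziafratis and Makarychev(2023)]{CM23} V. Chatziafratis and K. Makarychev. Triplet reconstruction and all other phylogenetic CSPs are approximation resistant. \emph{FOCS}, 2023.
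\bibitem[Cohen-Addad et al.(2024)]{CDKPT24} V. Cohen-Addad, D. Das, E. Kipouridis, N. Parotsidis, and M. Thorup. Fitting distances by tree metrics minimizing the total error within a constant factor. \emph{J. ACM}, 2024. arXiv:2110.02807.
\bibitem[De et al.(2014)]{DDFS14} A. De, I. Diakonikolas, V. Feldman, and R. Servedio. Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces. \emph{J. ACM}, 2014.
\bibitem[Diaconis and Graham(1977)]{DG77} P. Diaconis and R. Graham. Spearman's footrule as a measure of disarray. \emph{J. Roy. Statist. Soc. B}, 1977.
\bibitem[Erd\H{o}s(1964)]{Erdos64} P. Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 1964.
\bibitem[Gramm and Niedermeier(2003)]{GN03} J. Gramm and R. Niedermeier. A fixed-parameter algorithm for minimum quartet inconsistency. \emph{J. Comput. Syst. Sci.}, 2003.
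\bibitem[Gu\'edon and Vershynin(2016)]{GV16} O. Gu\'edon and R. Vershynin. Community detection in sparse networks via Grothendieck's inequality. \emph{Probab. Theory Related Fields}, 2016.
\bibitem[Jiang et al.(2000)]{JKL00} T. Jiang, P. Kearney, and M. Li. Some open problems in computational molecular biology. \emph{J. Algorithms}, 2000.
\bibitem[Jiang et al.(2001)]{JKL01} T. Jiang, P. Kearney, and M. Li. A polynomial time approximation scheme for inferring evolutionary trees from quartet topologies and its application. \emph{SIAM J. Comput.}, 2001.
\bibitem[Karpinski and Schudy(2009)]{KS09} M. Karpinski and W. Schudy. Linear time approximation schemes for the Gale--Berlekamp game and related minimization problems. \emph{STOC}, 2009.
\bibitem[Lin(2026a)]{Lin26a} C.-C. Lin. Strong testability of full quartet consistency with polynomial query bounds. arXiv:2608.00987, 2026.
\bibitem[Lin(2026b)]{Lin26b} C.-C. Lin. A logarithm-free subexponential algorithm for minimum quartet inconsistency. arXiv:2611.01569, 2026.
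\bibitem[Mao et al.(2018)]{MWR18} C. Mao, J. Weed, and P. Rigollet. Minimax rates and efficient algorithms for noisy sorting. \emph{ALT}, 2018. arXiv:1710.10388.
\bibitem[Rhodes(2020)]{Rhodes20} J. Rhodes. Topological metrizations of trees, and new quartet methods of tree inference. \emph{IEEE/ACM Trans. Comput. Biol. Bioinform.}, 2020.
\bibitem[Semple and Steel(2003)]{SS03} C. Semple and M. Steel. \emph{Phylogenetics}. Oxford University Press, 2003.
\bibitem[Shalev-Shwartz and Ben-David(2014)]{SSBD14} S. Shalev-Shwartz and S. Ben-David. \emph{Understanding Machine Learning}. Cambridge University Press, 2014.
\bibitem[Snir and Rao(2010)]{SR10} S. Snir and S. Rao. Quartets MaxCut: a divide and conquer quartets algorithm. \emph{IEEE/ACM Trans. Comput. Biol. Bioinform.}, 2010.
\bibitem[Snir and Yuster(2011)]{SY11} S. Snir and R. Yuster. A linear time approximation scheme for maximum quartet consistency on sparse sampled inputs. \emph{SIAM J. Discrete Math.}, 2011.
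\bibitem[Steel(1992)]{Steel92} M. Steel. The complexity of reconstructing trees from qualitative characters and subtrees. \emph{J. Classification}, 1992.
\bibitem[Tsybakov(2009)]{Tsybakov09} A. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.
\end{thebibliography}

\end{document}
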